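# Area-minimizing planes and the splitting of weighted three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castro and Rosales proved that a complete weighted 3-manifold with nonnegative Perelman scalar curvature and weighted mean convex boundary splits if it contains a compact area-minimizing free boundary annulus. We extend this to noncompact surfaces, under a weaker curvature bound that is sharp. The main new cases are planes and half-planes of Euclidean area growth. In particular, a complete oriented 3-manifold with nonnegative scalar curvature that contains an area-minimizing flat plane is flat, with no assumption at infinity. The proof rests on a monotonicity formula for the boundary angle of solutions of the Plateau problem.

## 1. Introduction

Throughout, $(M,g)$ is a connected, oriented, complete Riemannian 3-manifold, possibly with boundary, with a smooth density $f=e^\psi$. Its Perelman scalar curvature is
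$$S_f=\mathrm{Scal}-2\Delta\psi-|\nabla\psi|^2 .$$
A surface with unit normal $\nu$ has weighted mean curvature $H_f=H+\partial_\nu\psi$, where $H=\operatorname{div}\nu$. We write $H_f^{\partial}$ for this quantity on $\partial M$, with the outward normal. A hat denotes the double along the boundary, and has no effect if the boundary is empty.

Let $\Sigma\subset M$ be a connected, oriented, properly embedded surface, transverse to $\partial M$, with $\partial\Sigma=\Sigma\cap\partial M$. As in [CR], weighted area is counted only in the interior of $M$.

We say that $\Sigma$ is *minimizing up to a constant* if there is $C\ge0$ such that replacing $\Sigma$ by $\Sigma+\partial G$ lowers the weighted area by at most $C$, for every compactly supported integral 3-current $G$. If $C=0$, then $\Sigma$ is *homologically minimizing*. We call $\Sigma$ *stable* if it is a free boundary critical point of weighted area with nonnegative second variation. Homologically minimizing surfaces are stable.

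### Previous results

Under nonnegative (weighted) scalar and boundary mean curvature, the following minimizers are known to force flatness.

* **Compact surfaces.** Tori were treated by Cai–Galloway [CG], and with density by Espinar [Es]. Free boundary annuli were treated by Ambrozio [Am], and with density by Castro–Rosales [CR, Theorem 4.8].
* **Cylinders.** For $f=1$, Chodosh–Eichmair–Moraru [CEM] treated absolutely minimizing cylinders and incompressible homologically minimizing ones. Chai and Sun extended their theorem to spectral scalar curvature; see the account in [CH] and the related paper [ChS].
* **Half-cylinders and strips.** For $f=1$, Hong–Wang [HW] treated the absolutely minimizing ones.
* **Planes.** Carlotto–Chodosh–Eichmair [CCE] treated the case where $f=1$ and $M$ is *asymptotically flat*. This had been conjectured by Schoen.

### The new result

**Theorem 1.** *Suppose that $H_f^\partial\ge0$ and*
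$$S:=S_f+\kappa|\nabla\psi|^2\ge0\qquad\text{for some constant }0\le\kappa<\tfrac13 .$$
*Assume one of the following.*

**(a)** *$\Sigma$ is a plane or a half-plane. It is stable and minimizing up to a constant, and the unweighted areas of the intrinsic balls of $\hat\Sigma$ satisfy*
$$\liminf_{r\to\infty}\frac{|B_r|}{\pi r^2}\ge1. \tag{1}$$

**(b)** *$\Sigma$ is a homologically minimizing cylinder, half-cylinder or strip, and $\pi_1(\hat\Sigma)\to\pi_1(\hat M)$ is injective.*

**(c)** *$\Sigma$ is compact and homologically minimizing, and $\chi(\Sigma)\le0$.*

*Then $f$ is constant, $\Sigma$ is flat with geodesic boundary, and the normal exponential map $\Sigma\times\mathbb R\to M$ is a Riemannian covering.*

Nothing is assumed about $g$ or $f$ at infinity beyond the completeness of $g$.

The main case is (a). To my knowledge it is new even when $f=1$, $\partial M=\emptyset$ and $\Sigma$ is an absolutely minimizing flat plane. Case (b) adds weighted half-cylinders and strips. Case (c) is the Castro–Rosales splitting under the weaker curvature bound, and follows by their method. Compressible surfaces of the three types in (b) are not treated here; in particular, we do not answer the question in [CEM, Remark 3.3].

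Case (a) gives Schoen's conjecture without any decay rate or control of derivatives.

**Corollary 2.** *Let $f=1$, $\partial M=\emptyset$ and $\mathrm{Scal}\ge0$. Suppose that the complement of a compact set is diffeomorphic to $\{|x|>1\}\subset\mathbb R^3$, with $g_{ij}\to\delta_{ij}$ at infinity. If $M$ contains a noncompact homologically minimizing surface, then $M$ is isometric to $\mathbb R^3$.*

**Sharpness of (a).**

1. The constant in (1) is optimal. For each $\alpha\in(0,1)$ there is a complete nonflat plane $\Sigma$ with $K\ge0$ and $|B_r|/\pi r^2\to\alpha$. It is calibrated in $\Sigma\times\mathbb R$.
2. The theorem fails for $\kappa=\frac13$. Take $g=y^{-2}(dx_1^2+dx_2^2+dy^2)$ on $\{y>0\}$ and $f=y^3$. Then $S_f=-3=-\frac13|\nabla\psi|^2$, and the hyperbolic plane $\{x_1=0\}$ is calibrated for weighted area by $y\,dx_2\wedge dy$. The range $\kappa<\frac13$ corresponds to the range $\gamma<3$ in the three-dimensional spectral splitting theorem of Chai and Sun.
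3. Stability alone is not enough. There are nonflat metrics with $\mathrm{Scal}\ge0$ that are Euclidean on a half-space [CaS].

**Method.** Following Liu [Li] and [CCE, CEM], we perturb the geometry and solve Plateau problems. In [CCE, CEM], the resulting limit surfaces are controlled by the ambient asymptotics or by their topology. Neither is available for a plane in a general manifold.

Instead, we attach a flat half-space along $\Sigma$ and span its circles of radius $\rho$. If $\theta$ is the boundary angle of the solution, then the mean of $\log(\rho\tan\frac\theta2)$ is nondecreasing in $\rho$ when $S\ge0$. This turns any saving of area into an unbounded saving. The formula is modelled on Geroch monotonicity with jumps [HI], and divides by the lapse as in [BBN, CR]. A different monotonicity formula, for capillary surfaces in $\mathbb R^3$, appears in [EK].

## 2. Infinitesimal rigidity and the compact case

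Put $c=1-3\kappa>0$ and $\mathrm{Ric}_f=\mathrm{Ric}-\nabla^2\psi$. For a surface $W$, let $A$ be its second fundamental form, $K$ its Gauss curvature, $\eta$ its outward conormal, and $k$ the geodesic curvature of $\partial W$. The Gauss equation gives [CR, (4.1)]
$$\mathrm{Ric}_f(\nu,\nu)+|A|^2=\tfrac12\big(S_f+H_f^2+|A|^2+|\nabla^W\psi|^2\big)-K+\Delta_W\psi. \tag{2}$$
Let $\mathrm{II}$ be the second fundamental form of $\partial M$. Where $W$ meets $\partial M$ orthogonally,
$$\mathrm{II}(\nu,\nu)+k+\partial_\eta\psi=H_f^\partial. \tag{3}$$

Suppose that $H_f=-h$ on $W$ for an ambient function $h$, and that $u=e^w$ solves the linearized equation
$$\Delta_Wu+\langle\nabla^W\psi,\nabla^Wu\rangle+\big(\mathrm{Ric}_f(\nu,\nu)+|A|^2-\partial_\nu h\big)u=0. \tag{4}$$
Dividing by $u$ and using (2), we get
$$2K-2\Delta_W(w+\psi)=S-2\partial_\nu h+Q-\kappa|\nabla\psi|^2, \tag{5}$$
where
$$Q=h^2+|A|^2+|\nabla^Ww|^2+|\nabla^W(w+\psi)|^2 .$$
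Since $(\partial_\nu\psi)^2=(h+H)^2\le3(h^2+|A|^2)$, we have
$$|\nabla\psi|^2\le3Q,\qquad Q-\kappa|\nabla\psi|^2\ge cQ. \tag{6}$$

**Lemma 3.** *Let $S\ge0$ and $H_f^\partial\ge0$, and let $\Sigma$ be stable. Suppose that $\hat\Sigma$ is not simply connected, or that it satisfies (1). Then $A$, $K$, $\nabla\psi$ and $\mathrm{Ric}_f(\nu,\nu)$ vanish along $\Sigma$, and $k$ and $\mathrm{II}$ vanish along $\partial\Sigma$.*

*Proof.* Insert $\varphi/\sqrt f$ into the index form [CR, Proposition 3.5], and use (2), (3) and $(\partial_\nu\psi)^2\le 3|A|^2$. With unweighted measures and gradients taken on $\Sigma$, we obtain
$$\int_\Sigma\Big(\frac S2+\frac c2|A|^2+\frac{1-2\kappa}4|\nabla\psi|^2\Big)\varphi^2+\int_{\partial\Sigma}H_f^\partial\varphi^2\le\int_\Sigma\big(|\nabla\varphi|^2+\varphi\langle\nabla\varphi,\nabla\psi\rangle+K\varphi^2\big)+\int_{\partial\Sigma}k\varphi^2 .$$
Choose $\alpha$ with $\frac1{12}<\alpha<\frac{1-2\kappa}4$, and put $b=1+\frac1{4\alpha}<4$. Young's inequality gives, for compactly supported Lipschitz functions $\varphi$ on $\hat\Sigma$,
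$$\int\varphi^2\,d\mu\le q(\varphi):=b\int|\nabla\varphi|^2+\int\varphi^2\,d\omega .$$
Here $\omega=K\,da+2k\,ds$ is the curvature measure of $\hat\Sigma$, and $\mu\ge0$ is a measure that vanishes only if $S$, $A$, $\nabla^\Sigma\psi$ and $H_f^\partial$ all vanish.

It suffices to find cutoffs $\varphi_j$, equal to 1 on an exhausting sequence of sets, with $\limsup q(\varphi_j)\le0$. Indeed, this forces $\mu=0$. Cauchy–Schwarz for the nonnegative form $q$ then gives $\int\varphi\,d\omega=\lim q(\varphi_j,\varphi)=0$ for all test functions $\varphi$, so $K=0$ and $k=0$. The other assertions follow from $H_f=0$, (2), (3) and orthogonality along $\partial\Sigma$.

If $\Sigma$ is compact, take $\varphi_j=1$. Otherwise we use Pogorelov's method (cf. [BC]). Assume first that the metric of $\hat\Sigma$ is smooth. The length $l(r)$ of $\partial B_r$ satisfies the Fiala–Hartman inequality $l'\le2\pi\chi(B_r)-\omega(B_r)$ in the sense of distributions [SST]. For nonincreasing radial cutoffs, this gives
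$$q(\varphi)\le-2\pi\int(\varphi^2)'\chi(B_r)\,dr+\int\big(b\varphi'^2-(\varphi^2)''\big)l\,dr. \tag{7}$$
Take $\varphi=(1-r/R)_+^p$, with $p$ so large that $bp^2<2p(2p-1)$. Since $q\ge0$ and $\chi(B_r)\le1$, we get $|B_R|=O(R^2)$.

Next take $\varphi=\zeta(\log r/\log R)$, where $\zeta$ decreases smoothly from 1 to 0 on $[1,2]$. Then $\int|\nabla\varphi|^2\to0$ as $R\to\infty$. With $r=R^t$,
$$-\int(\varphi^2)''l\,dr=\int(\varphi^2)'''|B_r|\,dr=2\int_1^2(\zeta^2)'(t)\frac{|B_r|}{r^2}\,dt+O\Big(\frac1{\log R}\Big).$$
Under (1), this is at most $-2\pi+o(1)$. If $\hat\Sigma$ is not simply connected, it is at most $o(1)$, and $\chi(B_r)\le0$ for large $r$. In both cases (7) gives $\limsup q(\varphi)\le0$.

In general, $\hat\Sigma$ is a Riemann surface with metric $e^{2\lambda}g_*$, where $g_*$ is smooth and $\lambda$ is locally Lipschitz. Choose a smooth $\lambda'$ with $|\lambda'-\lambda|<\varepsilon$ and $\|\nabla(\lambda'-\lambda)\|_{L^2}<\varepsilon$. For $0\le\varphi\le1$, replacing $\lambda$ by $\lambda'$ changes $q(\varphi)$ by at most $2\varepsilon\|\nabla\varphi\|_{L^2}\le\varepsilon+\varepsilon\|\nabla\varphi\|_{L^2}^2$. It changes the asymptotic area ratio by a factor at most $e^{4\varepsilon}$. Apply the preceding argument with $b+\varepsilon<4$, and let $\varepsilon\to0$. ∎

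**Proof of Theorem 1(c).** By Lemma 3, $\chi(\Sigma)=0$. The implicit function theorem, as in [CR, Proposition 4.3], foliates a neighbourhood of $\Sigma$ by free boundary surfaces $\Sigma_t$ with constant $H_f=-h(t)$. The lapse $u>0$ solves (4), with $\partial_\nu h=h'/u$ and $\partial_\eta u=\mathrm{II}(\nu,\nu)u$. Integrating (5) and using (3) and (6), we get
$$2h'(t)\int_{\Sigma_t}u^{-1}\ge c\int_{\Sigma_t}Q .$$
The weighted area has derivative $-h\int uf$, and $h(0)=0$. Local minimality therefore forces $h=0$ and $Q=0$. So a neighbourhood of $\Sigma$ is a product with constant density.

The slices are again minimizing, and the continuation argument of [CR, Theorem 4.2] applies. No slice can become tangent to $\partial M$: by the maximum principle it would lie in $\partial M$ and have zero interior area. ∎

## 3. The monotonicity formula

Let $P$ be $\mathbb R^2$ or a flat cylinder of circumference at least 10. Let $r$ be the distance to the origin, or to a fixed closed geodesic, respectively. Put
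$$E_\rho=\{r\le\rho\},\qquad\Gamma_\rho=\partial E_\rho,\qquad L(\rho)=|\Gamma_\rho| .$$
In both cases $L'=2\pi\chi(E_\rho)$ and $\int^\infty d\rho/L=\infty$.

Let $\varepsilon_0>0$ be a small universal constant, fixed in Step 1 below. A *$\rho_1$-configuration* consists of data satisfying the following three conditions.

**(C1)** $N$ is a smooth oriented weighted 3-manifold without boundary. It contains $P\times(-\infty,1]$ as a closed subset, with the product metric and density 1. If $P$ is a cylinder, its circles are not null-homotopic in $N$.

We call the last coordinate $z$ and identify $P$ with $\{z=0\}$. Sets such as $\{z\ge1\}$ are understood to include the rest of $N$.

**(C2)** $U\Subset N$ is a smooth open set, and $h:U\to[0,\infty)$ is smooth and tends to $\infty$ at $\partial U$. The set $\{r\le\rho_1+2,\ |z|\le1\}$ lies in $U$, and $h$ vanishes on it.

**(C3)** Every set $\Omega\subset U$ whose weighted perimeter satisfies $\mathrm{Per}_f(\Omega;\{z\ge1\})\le|E_{\rho_1}|$ obeys
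$$|\Omega^1|\le\mathrm{Per}_f(\Omega;\{z\ge1\})+\varepsilon_0 .$$
Here $\Omega^1$ is the trace of $\Omega$ on $\{z=1\}$ from below.

For $1\le\rho\le\rho_1$ and $\Omega\subset U\cap\{z>0\}$, let $\Omega^0$ be the trace of $\Omega$ on $P$, and put
$$F_\rho(\Omega)=\mathrm{Per}_f(\Omega;\{z>0\})+|\Omega^0\triangle E_\rho|+\int_\Omega hf,\qquad\delta(\rho)=|E_\rho|-\min F_\rho .$$
The first two terms of $F_\rho$ are the weighted mass of the current $T=[E_\rho]+\partial[\Omega]$, whose boundary is $\Gamma_\rho$.

The term involving $h$ confines the minimizers, as for Gromov's $\mu$-bubbles [Gr, Zh]. Near $\partial U$, the function $h$ exceeds $|H_f|$ of the surfaces parallel to $\partial U$. By the divergence theorem, removing a fixed collar of $\partial U$ from $\Omega$ lowers $F_\rho$. So minimizers exist and stay in a fixed compact subset of $U$.

Taking $\Omega=\emptyset$ shows that $\delta\ge0$. Also $\delta$ is nondecreasing, because $F_{\rho'}\le F_\rho+|E_{\rho'}\setminus E_\rho|$ for $\rho<\rho'$.

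**Proposition 4.** *Given $P$ and $\rho_0\ge1$, there are $\rho_1>\rho_0$ and $\beta>0$ with the following property. In every $\rho_1$-configuration with $\delta(\rho_0)>0$, there are $\rho\in[\rho_0,\rho_1)$ and a minimizer of $F_\rho$ such that:*

* *the union $W$ of the components of $\operatorname{spt}T$ meeting $\Gamma_\rho$ is a smooth compact surface with $H_f=-h$;*
* *equation (4) has a positive solution $u=e^w$ on $W$ with*
$$\mathcal D:=\int_W\big(K-\Delta_W(w+\psi)\big)\le-\beta .$$

No curvature assumption is made here, and $\rho_1$ and $\beta$ do not depend on $N$.

*Proof.* **Step 1: estimates in the flat region.** Let $\Omega$ minimize $F_\rho$, and put $T'=[E_\rho]+\partial[\Omega\cap\{z<1\}]$. By (C3),
$$\mathbf M(T')\le F_\rho(\Omega)+\varepsilon_0\le|E_\rho|+\varepsilon_0 .$$
The projection of $T'$ to $P$ is $[E_\rho]$. Hence, for every Borel set $G\subset P$,
$$\delta(\rho)\le\varepsilon_0,\qquad\|T'\|(G\times\mathbb R)\le|G\cap E_\rho|+\varepsilon_0,\qquad\int(1-\langle\nu,e_z\rangle)\,d\|T'\|\le\varepsilon_0. \tag{8}$$

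In particular, $\Omega\cap\{z<1,\ r>\rho\}$ has volume at most $\varepsilon_0$. Consider a point $p$ with $r(p)\ge\rho+1$ and $z(p)\le\frac12$, and let $v(t)=|\Omega\cap B_t(p)|$. Since $h\ge0$, comparison with $\Omega\setminus B_t(p)$ gives $v^{2/3}\le Cv'$ for almost every $t<\frac12$. For small $\varepsilon_0$ this forces $v(\frac14)=0$. So $\operatorname{spt}T\cap\{z\le\frac12\}$ lies in $\{r\le\rho+1\}$.

In $\{r<\rho_1+2,\ |z|<1\}$, the current $T$ is locally mass minimizing. Indeed, a local competitor has the form $[E_\rho]+\partial[v]$ with $v$ an integer-valued BV function. Retracting onto $\{z\ge0\}$ and then truncating $v$ to $[0,1]$ do not increase its mass.

By (8), the mass of $T$ in a ball of radius $t<\frac12$ centred in $\{z\le\frac12\}$ is at most $\pi t^2+\varepsilon_0$. If the centre lies on $\Gamma_\rho$, it is at most $\frac12\pi t^2+\varepsilon_0$. We fix $\varepsilon_0$ so small that Allard's boundary and interior regularity theorems [Al], together with the last bound in (8), give the following.

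> In a ball of universal radius about any point of $\operatorname{spt}T\cap\{z\le\frac12\}$, the current $T$ is an upward oriented graph of multiplicity one over a subset of $P$. The graph has slope at most 1, and universal bounds on all derivatives up to the boundary.

Near $\Gamma_\rho$, the orientation forces the graph to lie over $E_\rho$. By interior regularity elsewhere, $\operatorname{spt}T$ is a smooth compact embedded surface with boundary $\Gamma_\rho$ and $H_f=-h$.

**Step 2: the boundary angle.** Let $\rho\ge\rho_0$, so that $\delta(\rho)>0$. The function $z\ge0$ is harmonic on $\operatorname{spt}T\cap\{z\le\frac12\}$.

Suppose a component of $\operatorname{spt}T$ touches $P$ at an interior point, or is contained in $\{z<\frac12\}$. By the maximum principle it lies in $P$, so it equals $E_\rho$. This contradicts $\delta(\rho)>0$.

Along $\Gamma_\rho$ we may therefore write
$$\nu=\sin\theta\,e_r+\cos\theta\,e_z,\qquad\eta=\cos\theta\,e_r-\sin\theta\,e_z,\qquad0<\theta\le\tfrac\pi4 .$$
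Every point of $\Gamma_\rho$ is joined within $W$ to a point of height $\frac12$ by a chain of the graphical patches from Step 1. By the area bound, at most $C|E_\rho|$ patches are needed. The Harnack inequality and Hopf's lemma, applied to $z$, give
$$\theta\ge\theta_0(P,\rho)>0. \tag{9}$$

Move $\Gamma_\rho$ by a horizontal vector field that is supported near $\Gamma_\rho$ and equals $e_r$ close to it. The first variation of area is $\int_{\Gamma_\rho}\cos\theta$. Hence, for almost every $\rho$,
$$\delta'(\rho)\ge\int_{\Gamma_\rho}(1-\cos\theta)\ge\int_{\Gamma_\rho}\tan^2\frac\theta2. \tag{10}$$

**Step 3: nesting.** For $\rho\le\rho'$, submodularity of perimeter and the inclusion $E_\rho\subset E_{\rho'}$ give
$$F_\rho(\Omega\cap\Omega')+F_{\rho'}(\Omega\cup\Omega')\le F_\rho(\Omega)+F_{\rho'}(\Omega').$$
Consequently $F_\rho$ has a largest minimizer $\Omega_\rho$, and $\Omega_\rho\subset\Omega_{\rho'}$. From now on we use these minimizers, and we define
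$$m(\rho)=\frac1{L(\rho)}\int_{\Gamma_\rho}\log\Big(L(\rho)\tan\frac\theta2\Big).$$

Limits of minimizers are minimizers. By Step 1 and interior regularity, the surfaces converge smoothly up to the boundary, with multiplicity one.

As $\rho'\downarrow\rho$, the limit of $\Omega_{\rho'}$ contains $\Omega_\rho$, so it equals $\Omega_\rho$. As $\rho'\uparrow\rho$, the limit is contained in $\Omega_\rho$, so its boundary angle is at most $\theta$. Thus
$$\limsup_{\rho'\uparrow\rho}m(\rho')\le m(\rho). \tag{11}$$

**Step 4: the derivative of $m$.** Let $D^+$ denote the upper right Dini derivative. We claim that for each $\rho\in[\rho_0,\rho_1)$, either $D^+m(\rho)=+\infty$, or (4) has a positive solution on $W$ with
$$L(\rho)\,D^+m(\rho)\ge\mathcal D. \tag{12}$$

Choose a vector field $Z$ near $W$ with $\langle Z,\nu\rangle>0$ and $Z=e_r$ near $\Gamma_\rho$. Let $t_j\downarrow0$. In the flow coordinates of $Z$, the surface for $\rho+t_j$ is, near $W$, the graph of a function $v_j\ge0$. We have $v_j=t_j$ on $\Gamma_\rho$, and $v_j\to0$ smoothly.

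Each $v_j$ solves a linear elliptic equation whose coefficients converge to those of the linearization. Put $M_j=\max v_j\ge t_j$. By Schauder estimates, along a subsequence $t_j/M_j\to a\in[0,1]$, and $\langle Z,\nu\rangle v_j/M_j$ converges in $C^2(W)$ to a solution $u\ge0$ of (4). This solution is not identically zero, and $u=a\sin\theta$ on $\Gamma_\rho$.

On $\Gamma_\rho$ the variation field is $ae_r=u\nu+a\cos\theta\,\eta$. The normal therefore varies by $-\nabla^Wu+a\cos\theta\,\nabla_\eta\nu$. The curve $\Gamma_\rho$ has curvature $L'/L$ in $P$, and $W$ is minimal near it. Hence
$$k=\frac{L'}L\cos\theta,\qquad\langle\nabla_\eta\nu,\eta\rangle=-\frac{L'}L\sin\theta .$$
Identify the curves $\Gamma_{\rho+t_j}$ with $\Gamma_\rho$ radially; this preserves normalized length. Their angles $\theta_j$ then satisfy, uniformly,
$$\frac{\theta_j-\theta}{M_j}\longrightarrow-\partial_\eta u-ak\sin\theta. \tag{13}$$

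Suppose that $a=0$. By Hopf's lemma, the limit in (13) is nonnegative and not identically zero. Since $M_j/t_j\to\infty$, we get $D^+m(\rho)=+\infty$.

Suppose that $a>0$. Then $u>0$ by the maximum principle, since every component of $W$ has boundary. The derivative of $\log\tan\frac\theta2$ is $1/\sin\theta$, and $\psi=0$ near $\Gamma_\rho$. So (13) and Gauss–Bonnet give
$$L\,D^+m\ge L'-\int_{\Gamma_\rho}(k+\partial_\eta w)=2\pi\chi(E_\rho)-2\pi\chi(W)+\mathcal D .$$
If $P$ is a plane, then $W$ is connected with nonempty boundary, so $\chi(W)\le1$. If $P$ is a cylinder, then no component of $W$ is a disk by (C1), so $\chi(W)\le0$. This proves (12).

**Step 5: conclusion.** By (9), $m(\rho_0)\ge m_0$ for some $m_0$ depending only on $P$ and $\rho_0$. Choose $\rho_1$ so large that
$$I:=\int_{\rho_0}^{\rho_1}\frac{d\rho}L>\varepsilon_0e^{2-2m_0},$$
and put $\beta=1/I$.

Suppose the proposition fails. By Step 4, the function $m(\rho)+\beta\int_{\rho_0}^\rho L^{-1}$ has $D^+>0$ everywhere. By (11), it is upper semicontinuous from the left. Such a function is nondecreasing: on any interval $[s,t]$, the set where it is at least its value at $s$ has a largest point, and that point must be $t$.

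Hence $m\ge m_0-1$ on $[\rho_0,\rho_1]$. Jensen's inequality and (10) give $\delta'\ge e^{2m}/L$ almost everywhere. Since $\delta$ is nondecreasing, $\delta(\rho_1)\ge e^{2m_0-2}I>\varepsilon_0$. This contradicts (8). ∎

## 4. Attaching a flat half-space

Assume now that (a) or (b) holds. By Lemma 3, $P=\hat\Sigma$ is a flat plane or cylinder, and we may normalize $f=1$ on $\Sigma$. In case (a), rescale $g$ so that the minimizing constant satisfies $C<\varepsilon_0/4$. In case (b) we have $C=0$, and we rescale so that $P$ has circumference at least 10.

There is a vector field near $\Sigma$ that is tangent to $\partial M$, equals $\nu$ on $\Sigma$, and has vanishing covariant derivative along $\Sigma$. To construct it, extend $M$ and $\Sigma$ slightly past the boundary, and take the gradient of the signed distance $t$ to $\Sigma$. Since $\mathrm{II}(\nu,\nu)=0$, its component normal to $\partial M$ is $O(t^2)$ on $\partial M$. Subtract an $O(t^2)$ extension of that component.

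In the flow coordinates of this field, locally uniformly on $\Sigma$,
$$g=g_\Sigma+dt^2+O(t^2),\qquad\psi=O(t^2). \tag{14}$$

Cut $M$ along $\Sigma$. To each of the two copies of $\Sigma$, attach a half-infinite product collar of density 1. By (14), the resulting metric and density are $C^{1,1}$.

Let $Y$ be a component of the result, and let $X\subset Y$ be the part coming from $M\setminus\Sigma$. Choose one collar in $Y$ and write it as $\Sigma\times(-\infty,3]$, with last coordinate $z$. Define the *defect*
$$\operatorname{def}(g,\psi)=\sup_{\Omega\text{ bounded}}\Big(|\Omega^1|-\mathrm{Per}_f\big(\Omega;\{z\ge1\}\cap\operatorname{int}Y\big)\Big).$$

We claim that $\operatorname{def}(g,\psi)\le C<\varepsilon_0/4$. Let $\Omega^+$ and $\Omega^-$ be the traces of $\Omega\cap X$ on the chosen copy of $\Sigma$ and on the other copy. Integration along vertical lines in the collars gives
$$\mathrm{Per}_f(\Omega;\{z\ge1\}\cap\operatorname{int}Y)-|\Omega^1|\ge\mathrm{Per}_f(\Omega;\operatorname{int}X)-|\Omega^+|+|\Omega^-| .$$
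The right side is the change in weighted area when $\pm\partial[\Omega\cap X]$, with the appropriate sign, is added to $\Sigma$. This proves the claim.

The defect also has the following semicontinuity property.

> **(D)** The inequality $\operatorname{def}<\varepsilon_0/4$ persists under $C^0$-small changes of $(g,\psi)$ supported in a fixed compact subset of $\{z>1\}$.

To see this, enclose the support in a compact Lipschitz domain $D\subset\{z>1\}$. If the new perimeter of $\Omega$ in $D$ exceeds the weighted area of $\partial D$, apply the old inequality to $\Omega\setminus D$. Otherwise, the old and new perimeters of $\Omega$ differ by a uniformly small amount.

Call $(g,\psi)$ *admissible* if it comes from the glued structure by a smooth change on a compact subset of $X$, and satisfies $S\ge0$, $H_f^\partial\ge0$ and $\operatorname{def}<\varepsilon_0/4$.

We use the following perturbation of the density. Let $v\le1$ be smooth, and put $\xi=e^{-\lambda/v}$ where $v>0$ and $\xi=0$ elsewhere. For $0\le s\le1$ and $\lambda\ge1$, on compact sets,
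$$\begin{aligned}S(g,\psi-s\xi)-S(g,\psi)&=s\big(2\Delta\xi+2(1-\kappa)\langle\nabla\psi,\nabla\xi\rangle-(1-\kappa)s|\nabla\xi|^2\big)\\&\ge s\xi v^{-4}\big(\lambda^2|\nabla v|^2-C'\lambda\big).\end{aligned} \tag{15}$$
For large $\lambda$, this is nonnegative on any given compact set where $dv\ne0$. The same $\lambda$ works for all structures $C^1$-close to $(g,\psi)$.

Fix an admissible structure and two small balls $B\Subset B'\Subset\operatorname{int}X$. Thicken an arc to obtain an embedded closed unit ball in $\operatorname{int}Y\cap\{z>2\}$ whose centre lies in $B$ and whose interior meets $\{z=\frac52\}$. Apply (15) with $v=1-|x|^2$ on this ball. This gives a compactly supported $\xi\ge0$ that is not identically zero on $\{z=\frac52\}$, and such that subtracting $s\xi$ from $\psi$ does not decrease $S$ outside $B$.

Write $\hat B$ and $\hat B'$ for the preimages of $B$ and $B'$ in $\hat Y$. The chosen collar gives a copy of $P\times(-\infty,3]$ in $\hat Y$.

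**Lemma 5.** *Let $s\in(0,1]$, let $\mathcal K\subset\hat Y$ be compact, and let $\varepsilon>0$. A neighbourhood of $\mathcal K\cup\hat B'\cup\{z\le1\}$ carries a smooth weighted structure $(g',\psi')$ such that:*

1. *it equals $(g,\psi-s\xi)$ on $\{z\le1\}\cup\hat B'$;*
2. *it is $\varepsilon$-close to $(g,\psi-s\xi)$ in $C^0$ on each half;*
3. *$S':=S(g',\psi')\ge-\varepsilon$ outside $\hat B$.*

*Proof.* This is a variant of Miao's smoothing [Mi] in which the density absorbs the errors. All estimates are on a fixed relatively compact neighbourhood of $\mathcal K$.

*Absorbing errors.* Consider a $C^1$-bounded family of structures indexed by $\tau\to0$, with $S\ge-C_1$ on a layer $\{|t|\le\tau\}$, where $|\nabla t|$ is close to 1. Choose an even function $b\in C_c^\infty(\mathbb R)$ with $b''\le-C_1$ on $[-1,1]$ and $b''\le\varepsilon'$ everywhere.

Adding $\tau^2b(t/\tau)$ to $\psi$ is a change that tends to zero in $C^1$. It changes $S$ by $-2b''(t/\tau)|\nabla t|^2+O(\tau)$. So it removes the error in the layer, at a cost of at most $3\varepsilon'$ elsewhere.

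*Smoothing along $\Sigma$.* Along each copy of $\Sigma$, let $t\ge0$ be the side of $X$. Multiply the $O(t^2)$ terms in (14) by $\zeta(t/\tau)$, where $\zeta$ is smooth, $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. The resulting structures are smooth, bounded in $C^2$, and converge in $C^1$. After absorbing the error, $S\ge-3\varepsilon'$ and $H_f^\partial\ge-o(1)$.

To restore $H_f^\partial\ge0$, subtract from $\psi$ an $o(1)$ multiple of a fixed nonnegative function. For this function take a boundary defining function times a cutoff that vanishes on $\{z\le2\}\cup B'$ and is positive on the relevant part of $\partial Y$. This changes $S$ by $o(1)$. Now subtract $s\xi$, using (15), and fix $\tau$.

*Doubling.* In Fermi coordinates of the boundary, write the metric as $dy^2+g_y$. Let $\mu$ be the weighted mean curvature of the level surfaces with respect to $\partial_y$. Then $\mu\le0$ at $y=0$, and
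$$S_f=S_f(g_y,\psi_y)-|A|^2-\mu^2-2\partial_y\mu ,$$
where the first term is intrinsic to the level surface.

Let $\sigma>0$ be smooth, even and convex, with $\sigma(y)=|y|$ for $|y|\ge1$. With a new parameter $\tau\to0$, replace $y$ by $\tau\sigma(y/\tau)$ in $g_y$ and $\psi_y$. This gives smooth structures on the double that are bounded in $C^1$ and converge in $C^0$.

The only possibly unbounded term in $S$ is $-2\tau^{-1}\sigma''\mu(\tau\sigma)$. It is bounded below, because $\mu(0)\le0$. Absorb the error as above. The substitution changes nothing on $\{z\le2\}$, so we may multiply the absorbing term by a fixed cutoff vanishing on $\{z\le\frac32\}$. ∎

## 5. Flatness

**Proposition 6.** *For every admissible structure, $\nabla\psi=0$ and $\mathrm{Scal}=0$ on $X$. Moreover, a dense set of points of $X$ lie on pieces of flat totally geodesic surfaces.*

*Proof.* Fix $B$, $B'$ and $\xi$ as above. By (D), $(g,\psi-s\xi)$ has defect less than $\varepsilon_0/4$ for small $s>0$. Its double has defect less than $\varepsilon_0/2$. Fix such an $s$. We make three choices in order.

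*The radii.* Let $\gamma=\int_{\{z=5/2\}}(1-e^{-s\xi})>0$. Since $P$ is parabolic, there is a compactly supported function $v:P\to[0,\frac52]$ that equals $\frac52$ on any prescribed compact set and has $\int|\nabla v|^2<\gamma$. For a suitable such $v$ and large $\rho_0$, its graph over $E_{\rho_0}$ has weighted area at most $|E_{\rho_0}|-\gamma/2$. Let $\rho_1$ and $\beta$ be given by Proposition 4.

*The confining function.* Let $\mathcal K_0\subset\hat Y$ be a compact set containing $\hat B'$ and $\{r\le\rho_1+2,\ -1\le z\le3\}$. The function $d_0=\frac12\operatorname{dist}(\mathcal K_0,\cdot)-1$ is proper. For large $\Lambda$, apply Lemma 5 with $\mathcal K=\{d_0\le\Lambda+1\}$, and call the resulting manifold $N$.

Choose a smooth function $d$ on $N$ with $|d-d_0|\le\frac12$ and $|\nabla d|\le1$, having $\Lambda$ as a regular value. With $\zeta:\mathbb R\to[0,1]$ as in Lemma 5, put
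$$U=\{d<\Lambda\},\qquad h=\frac{2\zeta(d)}{c(\Lambda-d)} .$$
Then $h=0$ on $\mathcal K_0$. The function $ch^2-2|\nabla h|$ is nonnegative outside the fixed compact set $\{d_0\le2\}$, and it is at least $-O(1/\Lambda)$ on that set.

*The errors.* Every minimizer has weighted area at most $|E_{\rho_1}|$. Its unweighted area in any fixed compact set is therefore bounded. Choose first $\Lambda$ large and then $\varepsilon$ small. We can then ensure that:

* (C3) holds, by the defect bound and $C^0$-closeness;
* $\delta(\rho_0)>0$, by comparison with the graph of $v$;
* over any minimizing surface, the negative part of $ch^2-2|\nabla h|$ and the negative part of $S'$ outside $\hat B'$ have total integral at most $\beta$.

In case (b), condition (C1) holds because collapsing the collars maps $N$ to $\hat M$ and $P$ onto $\hat\Sigma$.

Proposition 4, with (5) and (6), now gives a surface $W=W_s$ and a function $w$ such that
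$$\int_{W\cap\hat B'}S'+c\int_W\big(|A|^2+|\nabla^Ww|^2+|\nabla^W(w+\psi')|^2\big)\le-\beta<0. \tag{16}$$
Since $S'\ge0$ on $\hat B'\setminus\hat B$, the surface $W$ meets $\hat B$. Identify a copy of $B$ that it meets with $B$ itself.

On $\hat B'$ we have $S'\ge S-O(s)$. Comparison with $\Omega\setminus\hat B'$ bounds the area of $W\cap\hat B'$ independently of $s$. Hence (16) gives
$$\int_{W\cap B'}\big(S+|A|^2+|\nabla^Ww|^2+|\nabla^W(w+\psi')|^2\big)=O(s).$$

Let $s\to0$. In $B'$, the surface $W_s$ is a union of components of a boundary that minimizes weighted area for $(g,\psi-s\xi)$. A subsequence therefore converges smoothly on compact subsets of $B'$ to a surface $W_0$ that meets $\overline B$ and has $H_f=0$.

On $W_0$ we have $S=0$, $A=0$ and $\nabla^{W_0}\psi=0$, and hence $\nabla\psi=0$. Testing (5) against compactly supported functions and passing to the limit gives $K=0$ on $W_0$. Since $B$ was arbitrary, the proposition follows by continuity. ∎

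Apply this to each component $Y$ with its original structure. We obtain $f=1$ and $\mathrm{Scal}=0$ on $M$.

**Lemma 7.** *$M$ is flat and $\partial M$ is minimal.*

*Proof.* We use the following theorem of Corvino [Co, Theorem 1]. Suppose that $V=0$ is the only solution of
$$\nabla^2V-(\Delta V)g-V\,\mathrm{Ric}=0 \tag{17}$$
on a smooth relatively compact domain $D$. Then for each $\phi\in C_c^\infty(D)$ and small $t$, there is a smooth metric $g_t$, equal to $g$ outside $D$, with scalar curvature $\mathrm{Scal}+t\phi$. Moreover, $g_t\to g$ uniformly as $t\to0$.

Suppose that $\mathrm{Ric}\ne0$ throughout a small ball $D\Subset\operatorname{int}X$. Along a flat totally geodesic surface, the Gauss and Codazzi equations and $\mathrm{Scal}=0$ give $\mathrm{Ric}(\nu,\cdot)=0$. By Proposition 6 and continuity, $\mathrm{Ric}$ has eigenvalues $\lambda,-\lambda,0$ on $D$, with $\lambda\ne0$.

The kernel of $\mathrm{Ric}$ is thus spanned by a smooth unit field $\nu$. The derivative $\nabla\nu$ vanishes on $\nu^\perp$ at a dense set of points, hence everywhere. So $\nu^\perp$ is integrable, with flat totally geodesic leaves.

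After shrinking $D$, we may write $g=u^2dt^2+|d\mathsf w|^2$, with $u>0$ and $\mathsf w$ a complex coordinate on the leaves. On each leaf, $\mathrm{Ric}$ restricts to the trace-free tensor $-u^{-1}\operatorname{Hess}u$.

Let $V$ solve (17). Taking the trace gives $\Delta V=0$, so $\nabla^2V=V\,\mathrm{Ric}$. Hence $u$ and $V$ are harmonic on each leaf, and
$$u_{\mathsf{ww}}=-uq,\qquad V_{\mathsf{ww}}=Vq,\qquad q=\mathrm{Ric}(\partial_{\mathsf w},\partial_{\mathsf w})\ne0 .$$
The function $V/u=-V_{\mathsf{ww}}/u_{\mathsf{ww}}$ is real and holomorphic, so it is locally constant on each leaf. Then $Vq=V_{\mathsf{ww}}=(V/u)u_{\mathsf{ww}}=-Vq$, and $V=0$.

Corvino's theorem and (D) now give an admissible structure whose scalar curvature is positive somewhere. This contradicts Proposition 6. So $M$ is flat.

Next suppose that $\partial M$ has positive mean curvature at some point $p\in X$. In a boundary chart, take a small coordinate ball that contains $p$ and whose centre $x_0$ lies outside $M$. Let $r_0$ be its radius, and apply (15) with $v=r_0^2-|x-x_0|^2$. For small $s>0$, the structure $(g,-s\xi)$ is admissible by (D), and its density is not constant. This again contradicts Proposition 6. ∎

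## 6. The product structure

We finish the proof of Theorem 1(a) and (b). The Hopf differential of the minimal surface $\partial M$ is holomorphic, and it vanishes along $\partial\Sigma$ by Lemma 3. So the components of $\partial M$ that meet $\Sigma$ are totally geodesic.

Double $M$ along these components, if there are any. We obtain a complete flat manifold $M'$ with minimal boundary, containing $\hat\Sigma$ in its interior. We show that $\partial M'=\emptyset$, by a version of the Hoffman–Meeks half-space argument [HM].

Fix a side of $\hat\Sigma$. For $x$ in the universal cover $\mathbb R^2$ of $\hat\Sigma$, let $\tau(x)\in(0,\infty]$ be the first time at which the normal geodesic from $x$ meets $\partial M'$. The function $\tau$ is lower semicontinuous. The normal exponential map is a local isometry on $\{0\le t<\tau(x)\}\subset\mathbb R^3$.

If a smooth function $v$ touches $\tau$ from below, then the image of its graph touches $\partial M'$ from inside. At the point of contact, therefore,
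$$\mathcal Mv:=\operatorname{div}\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}\le0 .$$
On the other hand, for small $\varepsilon>0$ and $|x|\ge2$,
$$\mathcal M\big(-\varepsilon\sqrt{\log|x|}\big)=\frac{\varepsilon\,(1+O(\varepsilon^2))}{4|x|^2(\log|x|)^{3/2}}>0 .$$
So $\tau+\varepsilon\sqrt{\log|x|}$ attains its minimum over $\{|x|\ge2\}$ on the circle $|x|=2$. Letting $\varepsilon\to0$, we see that $\tau$ attains its infimum $\tau_0$ in the disk $\{|x|\le2\}$.

Suppose that $\tau_0<\infty$. The strong maximum principle shows that the whole plane $\{t=\tau_0\}$ maps into $\partial M'$.

* If $\partial\Sigma\ne\emptyset$, this is impossible, because the normal geodesics from $\partial\Sigma$ stay in the components along which we doubled.
* If $\partial\Sigma=\emptyset$, push $E_\rho\subset\Sigma$ into $\partial M$ along the normal geodesics. This changes the interior area by at most $\tau_0L(\rho)-|E_\rho|$, which tends to $-\infty$. This contradicts the minimizing hypothesis.

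Hence $\tau\equiv\infty$ on both sides. The normal exponential map $\hat\Sigma\times\mathbb R\to\operatorname{int}M'$ is a local isometry from a complete manifold. It is therefore a covering, and $\partial M'=\emptyset$.

If $\partial\Sigma\ne\emptyset$, the lifts of $\partial M$ to $\mathbb R^3$ are disjoint planes, one of which is vertical. So all of them are vertical, and the preimage of $\partial M$ in $\hat\Sigma\times\mathbb R$ is $\partial\Sigma\times\mathbb R$. The covering thus restricts to a covering $\Sigma\times\mathbb R\to M$. ∎

## 7. Proof of Corollary 2

Let $a(r)$ be the area of the intrinsic ball $B_r\subset\Sigma$. The lower density bound for minimizers is uniform on the end, since it depends only on local isoperimetric constants. So $a(r)\to\infty$. By properness, $\partial B_r$ leaves every compact subset of $M$. For almost every $r$, it is an integral cycle of mass at most $a'(r)$.

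In the chart at infinity, let $Z_r$ be a Euclidean mass-minimizing filling of this cycle in $\mathbb R^3$. The isoperimetric inequality gives $\mathbf M(Z_r)\le(1+o(1))\,a'(r)^2/4\pi$.

Fix a large $R$. By the monotonicity formula for minimal surfaces, the mass of $Z_r$ in $\{|x|\le R\}$ is $o(1)\mathbf M(Z_r)$. Project this part radially onto $\{|x|=R\}$ from a suitable centre. By the Federer–Fleming averaging argument, its mass grows by at most a constant factor. We obtain a filling $Z_r'$ in $M$.

Since $M$ is a closed oriented manifold with a point removed, classes in $H_2(M;\mathbb Z)$ are determined by their intersection numbers with finitely many fixed loops. For large $R$, these loops are disjoint from $Z'_r$. So the class of $Z_r'-[B_r]$ is independent of $r$ for large $r$, and can be cancelled by a fixed cycle.

Given $\varepsilon>0$, homological minimality therefore yields, for a suitable $R$ and almost every large $r$,
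$$a(r)\le(1+\varepsilon)\frac{a'(r)^2}{4\pi}+C_\varepsilon .$$
Integrating and letting $\varepsilon\to0$ gives (1). By Lemma 3, $\Sigma$ is a flat plane. By Theorem 1(a), $M$ is flat. A complete flat manifold with Euclidean volume growth is $\mathbb R^3$. ∎
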